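\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,braket,enumitem}
\usepackage{hyperref}
\setlist{itemsep=0em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ftwo}{\mathbb F_2}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\capa}{cap}

\title{Tight quantum query bounds on bipartiteness testing and a polynomially stronger lower bound on expansion testing in the bounded-degree graph model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

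\begin{abstract}
We consider the quantum query complexity of testing bipartiteness and expansion of $N$-vertex graphs of bounded degree. Ambainis, Childs, and Liu (2011) gave testers with $\widetilde O(N^{1/3})$ and $\widetilde O(N^{1/3+3\mu})$ queries respectively, where $\mu$ controls the expansion gap. Kayal, Sen, and Szab\'o (2026) proved lower bounds of $\Omega(N^{1/3}/\log N)$ and $\Omega(N^{1/3}/\log^{4/3}N)$. We improve both lower bounds and show that the two problems have different exponents.

Bipartiteness testing has complexity $\Theta(N^{1/3})$, with no logarithmic factor on either side. At distance $\eps$ we prove a lower bound of $\Omega(\eps^{-2/3}N^{1/3})$ and give a tester with $O(\eps^{-5}N^{1/3})$ queries. Its analysis also yields an optimal $O(\sqrt N)$-query classical tester for constant $\eps$. Expansion testing is polynomially harder: for small constants $\alpha'\le\alpha$, distinguishing $\alpha$-expanders from graphs that are far from $\alpha'$-expanders takes $N^{1/3+\Omega(\alpha'/\alpha)}$ quantum queries. For fixed $\alpha$, the exponent is therefore $1/3+\Theta(\alpha')$. The lower bounds use compressed permutation oracles together with percolation on the recorded graph.
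\end{abstract}

\section{Introduction}

A property tester reads a small part of a large object and decides whether the object has a given property or is far from having it. In the \emph{bounded-degree model}~\cite{GR02}, the object is an $N$-vertex graph of constant maximum degree $d$, accessed through its adjacency lists. The graph is $\eps$-far from a property if at least $\eps dN$ edges must be changed to obtain the property.

Two basic problems in this model are \emph{bipartiteness testing} and \emph{expansion testing}. In the second, the tester must accept $\alpha$-expanders and reject graphs that are $\eps$-far from all $\alpha'$-expanders. Classically, both need $\Omega(\sqrt N)$ queries~\cite{GR02}. For bipartiteness, Goldreich and Ron~\cite{GR99} gave a tester with $\widetilde O(\sqrt N)$ queries, and Fei and Rubinfeld~\cite{FR26} recently reduced this to $O(\sqrt N\log N)$. For expansion, Chiplunkar, Kapralov, Khanna, Mousavifar, and Peres~\cite{CKKMP18} raised the lower bound to $N^{1/2+\Omega(\alpha')}$. Bounds with exponent above $1/2$ are also known for approximating Max-Cut~\cite{Yos11,CKKMP18} and for expansion without connectivity~\cite{Mel26}.

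In the quantum setting, Ambainis, Childs, and Liu~\cite{ACL11} tested bipartiteness with $\widetilde O(N^{1/3})$ queries. Their method, applied to the walks of~\cite{FR26}, gives $O(N^{1/3}\log N)$. For every $0<\mu<1/4$, they also tested expansion with $\alpha'=\Theta(\mu\alpha^2)$ using $\widetilde O(N^{1/3+3\mu})$ queries, and they proved an $\widetilde\Omega(N^{1/4})$ lower bound for that problem. The best lower bounds so far are due to Kayal, Sen, and Szab\'o~\cite{KSS26}: $\Omega(N^{1/3}/\log N)$ for bipartiteness and $\Omega(N^{1/3}/\log^{4/3}N)$ for expansion.

The authors of~\cite{KSS26} ask for the correct powers of $\log N$, for the dependence on $\eps$, and for the dependence on the gap between $\alpha$ and $\alpha'$. The last question concerns more than logarithms, because for each constant $\alpha'>0$ the known bounds on expansion testing differ by a power of $N$. This leaves the following question.
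\begin{center}
\emph{Is $N^{1/3}$ the quantum query complexity of these two problems?}
\end{center}

\subsection{Our results and techniques}
\subsubsection{Main results}

The answer is yes for bipartiteness and no for expansion. All results hold for every fixed $d\ge3$, and the lower bounds allow two-sided error.

\begin{theorem}[Informal statement of Theorems~\ref{thm:bip} and~\ref{thm:upper}]\label{thm:inf-bip}
For every sufficiently small constant $\eps$, the quantum query complexity of $\eps$-testing bipartiteness is $\Theta(N^{1/3})$. If $\eps$ may depend on $N$, it lies between $\Omega(\eps^{-2/3}N^{1/3})$ and $O(\eps^{-5}N^{1/3})$.
\end{theorem}

\begin{theorem}[Informal statement of Theorem~\ref{thm:exp}]\label{thm:inf-exp}
There is an absolute constant $c>0$ such that, for all sufficiently small constants $\alpha'\le\alpha$ and $\eps\le\alpha'/(3d)$, expansion testing requires $\Omega(N^{1/3+c\alpha'/\alpha})$ quantum queries.
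\end{theorem}

This is the regime treated in~\cite{KSS26}, whose proof takes $\alpha$ to be a small constant, $d=4$, and $\eps=\alpha'/12$. The constant $c$ is small, and we have not optimized it. Together with~\cite{ACL11}, the theorem shows that for fixed $\alpha$ and $d$ the complexity is $N^{1/3+\Theta(\alpha')}$. In this regime, the exponent $1/3$ is thus reached only in the limit $\alpha'\to0$.

The proofs have two further consequences. A \emph{tolerant} bipartiteness tester, which must also accept graphs that are $\eps'$-close to bipartite, needs $N^{1/3+\Omega(\eps'/\eps)}$ quantum queries (Theorem~\ref{thm:bip}). The \emph{classical} complexity of bipartiteness testing is $\Theta(\sqrt N)$ (Corollary~\ref{cor:classical}), which removes the logarithm in~\cite{FR26} for graphs of bounded degree.

\subsubsection{Technical overview}

\paragraph{The lower bound of \cite{KSS26}.}
For bipartiteness, that paper puts a bit on each edge of a union of three random matchings. The bits are either uniform or of the form $\xi_u+\xi_v$ for a hidden vertex labeling $\xi$. The two cases look the same on forests, and the polynomial method turns this into a query lower bound. Our starting point is the same comparison, and we reuse their reduction from signed graphs to bipartiteness.

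\paragraph{Lower bounds.}
As in the classical noisy parity problem of~\cite{CKKMP18}, we corrupt a small fraction of the planted bits. The difficulty is that with more than $N^{1/3}$ queries a quantum algorithm does find cycles. We have to show that these cycles are of little use to it.

We describe the noise by erasures, a standard device in the study of broadcasting on trees~\cite{EKPS00}. A hidden random set $W$ contains each edge with probability $2^{-\theta}$. Edges in $W$ keep their planted bit, and the others receive a uniform bit. We record the algorithm's knowledge of the graph in the database $D$ of a compressed permutation oracle~\cite{Zha19,Car25,CM26}. We then compare the uniform and planted computations through a map that almost commutes with queries. Comparisons of this general kind are used, for example, in~\cite{BR18,CGZ26}.

Our main lemma bounds the error of one query by $O(\sqrt{K/N})$. Here $K$ is the number of vertices joined to the ends of the queried edge by recorded edges \emph{that lie in $W$}. Without noise, $K=O(q)$ after $q$ queries, which gives $q=\Omega(N^{1/3})$. With noise, we evaluate the error on the uniform computation, which is independent of $W$. Then $K$ is the size of a percolation cluster in a graph with $q$ edges and few cycles, and its mean is polynomially smaller than $q$. This gives $q=\Omega(N^{(2+\theta)/(6+\theta)})$.

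To obtain the dependence on $\eps$ and $\alpha$, we write each matching as a product of $L$ random matchings and show that this multiplies the complexity by $L$. We pass to expansion by taking a double cover, as in~\cite{CKKMP18}.

\paragraph{Bipartiteness tester.}
By an argument of Trevisan~\cite{Tre12}, a graph that is far from bipartite has a large induced subgraph whose signless Laplacian is bounded away from zero. We show that a single random walk of length $m$ either finds an odd cycle or visits $\Omega(m)$ distinct vertices of this subgraph, with constant probability. In the second case, every extension of the $2$-coloring of the visited set has energy $\Omega(m)$. An electric-network quantum walk~\cite{Bel13} detects this with $O(\sqrt{N/m})$ queries, and we take $m=N^{1/3}$. Growing a seed set before a quantum walk is an idea of Apers~\cite{Ape19,Ape20}. No walk has to mix in our analysis, which is why no logarithm appears.

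\subsection{Open problems}
For bipartiteness, the exponent of $1/\eps$ is between $2/3$ and $5$, and we do not determine it. For expansion, the excess of the exponent over $1/3$ is between $\Omega(\alpha'/\alpha)$ and $O(\alpha'/\alpha^2)$, so its dependence on $\alpha$ is open. Our expansion bound also leaves open the case where $\eps$ is much larger than $\alpha'$.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects definitions and the results we use. Sections~\ref{sec:bip} and~\ref{sec:exp} contain the two lower bounds, and Section~\ref{sec:upper} contains the tester. Four supporting lemmas are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$ and use $\triangle$ for symmetric difference. The cycle rank $\beta(D)$ of a multigraph $D$ is the number of edges outside a spanning forest. Two parallel edges form a cycle. From here on, constants hidden by $O(\cdot)$ and $\Omega(\cdot)$ depend only on $d$ unless stated otherwise.

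\subsection{Query model and property testing}

A quantum query to a string $x$ is the unitary $\ket{i,y}\mapsto\ket{i,y\oplus x_i}$. For a partial Boolean function $f$, let $Q(f)$ be the number of queries needed to compute it with error at most $1/3$. A simple graph $G$ on $[N]$ of maximum degree at most $d$ is given by the string whose entry $(v,i)\in[N]\times[d]$ is the $i$-th neighbor of $v$, or $\bot$ if there is none.

The graph is \emph{$\eps$-far} from a property if at least $\eps dN$ edge insertions and deletions are needed to obtain it, and \emph{$\eps'$-close} if at most $\eps'dN$ suffice. For a vertex set $U$, let $\partial_G(U)$ be the set of vertices outside $U$ with a neighbor in $U$. We call $G$ an \emph{$\alpha$-expander} if $|\partial_G(U)|\ge\alpha|U|$ whenever $|U|\le N/2$.

The \emph{edge expansion} $h(G)$ of a multigraph is the minimum of $e(U,U^c)/\min\{|U|,|U^c|\}$ over nontrivial cuts, where $e(\cdot,\cdot)$ counts edges between two sets. A graph of maximum degree three is an $(h(G)/3)$-expander. The following routine fact is proved in Appendix~\ref{app:contract}.

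\begin{lemma}\label{lem:contract}
Partition the vertices of a multigraph $G$ into at least two connected parts, each of size at most $b$. Let $G'$ be obtained by contracting the parts and discarding loops. If $G'$ has maximum degree at most $\Delta$, then $h(G)\ge h(G')/(2b\Delta)$.
\end{lemma}

\subsection{Signed graphs, frustration, and double covers}

A \emph{signed graph} $H$ is a multigraph with a sign $s_e\in\Ftwo$ on each edge. A vertex labeling $\xi$ with values in $\Ftwo$ \emph{violates} $e=uv$ if $\xi_u+\xi_v\ne s_e$. The \emph{frustration} $\fr(H)$ is the least number of edges violated by a labeling. The \emph{double cover} $\widetilde H$ has vertex set $V(H)\times\Ftwo$, and each edge $e=uv$ gives the two edges $\{(u,b),(v,b+s_e)\}$, $b\in\Ftwo$.

\begin{definition}[Base instance]
Let $V=V_0\sqcup V_1$ consist of two copies of $[n]$, and let $\cI=V_0\times[3]$. A base instance $H$ consists of bijections $\pi_1,\pi_2,\pi_3:V_0\to V_1$ and signs $s\in\Ftwo^{\cI}$. The edge with \emph{name} $(x,j)\in\cI$ has color $j$, joins $x$ to $\pi_j(x)$, and has sign $s_{(x,j)}$. A query specifies a \emph{port} $(u,j)\in V\times[3]$. It returns the other endpoint and the sign of the color-$j$ edge at $u$.
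\end{definition}

\subsection{The compressed permutation oracle and the adversary bound}\label{sec:tools}

A \emph{database} $D$ is a triple of partial matchings between $V_0$ and $V_1$, one for each color. We view it as a multigraph on $V$ of maximum degree three. Its edges have distinct names, which form a set $\cI(D)\subseteq\cI$.

Fix a port $p=(u,j)$ and a database $D$ with no edge at $p$. Let $Y$ be the set of vertices on the side opposite to $u$ that have no edge of color $j$. For $v\in Y$, let $D_v$ be $D$ with the color-$j$ edge $uv$ added. The span of $\ket D$ and the $\ket{D_v}$ is a \emph{block}. For fixed $p$, the database space is the orthogonal sum of the blocks. The \emph{compression operator} $C_p$ acts on each block by
\begin{equation}\label{eq:C}
C_p=I-\Phi,\qquad \Phi=\ket\phi\!\bra\phi,\qquad \ket\phi=\ket D-\frac1{\sqrt{|Y|}}\sum_{v\in Y}\ket{D_v}.
\end{equation}
Since $\|\phi\|^2=2$, it is a unitary involution. It exchanges $\ket D$ with the uniform superposition of the $\ket{D_v}$. We write $C$ for $C_p$ controlled on a register holding $p$.

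A \emph{swap query} at $p=(u,j)$ exchanges a blank symbol with the color-$j$ partner of $u$ in an answer register. It is a forward query to $\pi_j$ if $u\in V_0$, and an inverse query otherwise. Its \emph{compressed} version is $C_pS_pC_p$. Here $S_p$ performs the exchange using the partner recorded in the database, and does nothing if no partner is recorded. The database starts empty.

\begin{theorem}[{Carolan and Majenz \cite[Corollary~4.2]{CM26}}]\label{thm:CM}
Let $n\ge\max\{3,3q-1\}$, and consider an algorithm that makes $q$ forward or inverse swap queries to a uniformly random permutation of $[n]$. Replacing its queries by compressed queries changes its acceptance probability by at most
\[
\frac{120q}{\sqrt{n-q+1}}+\frac{q(q+1)}{n-2q+1}.
\]
\end{theorem}

Since the change is also at most $1$, it is $O(q/\sqrt n)$ for all $q$. The same bound holds for three independent permutations, by replacing them one at a time.

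\begin{theorem}[Adversary bound \cite{HLS07,LMRSS11}]\label{thm:adv}
Let $f$ be a partial Boolean function on strings over a finite alphabet. For each position $p$, let $\Delta_p$ be the $f^{-1}(1)\times f^{-1}(0)$ matrix whose $(x,y)$ entry is $1$ if $x_p\ne y_p$ and $0$ otherwise. Up to absolute constant factors, $Q(f)$ is the maximum of $\|\Gamma\|$ over real matrices $\Gamma$ whose entrywise products satisfy $\|\Gamma\circ\Delta_p\|\le1$ for all $p$.
\end{theorem}

\section{Quantum query lower bound for bipartiteness testing}\label{sec:bip}

\begin{theorem}[Lower bound in Theorem~\ref{thm:inf-bip}]\label{thm:bip}
There is an absolute constant $C_0$ such that the following holds. Let $d\ge3$, $C_0/N\le\eps\le1/(100d)$, and $0\le\eps'\le\eps/2$. Distinguishing graphs that are $\eps'$-close to bipartite from graphs that are $\eps$-far from bipartite requires
\[
\Omega\bigl(\eps^{-1}(\eps N)^{1/3+\eps'/(880\eps)}\bigr)
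\]
quantum queries. In particular, $\eps$-testing bipartiteness requires $\Omega(\eps^{-2/3}N^{1/3})$ queries.
\end{theorem}

Both of our lower bounds come from one intermediate problem. Set $h_0=1/2600$. Call a base instance $H$ \emph{$\eta$-balanced} if $\fr(H)\le\eta n$. Call it \emph{generic} if $\fr(H)\ge0.15n$ and $h(\widetilde H)\ge h_0$.

\begin{theorem}\label{thm:base}
There is an absolute constant $n_0$ such that, for all $n\ge n_0$ and $0\le\eta\le1/10$, distinguishing $\eta$-balanced base instances from generic ones requires $\Omega(n^{1/3+\eta/110})$ quantum queries.
\end{theorem}

\subsection{Description of our hard instances}

For $W\subseteq\cI$, define a distribution $\cD_W$ as follows. Choose $\pi_1,\pi_2,\pi_3$, a labeling $\xi\in\Ftwo^V$, and $z\in\Ftwo^{\cI\setminus W}$ uniformly and independently. Put $z_e=0$ for $e\in W$. If the edge named $e$ joins $u$ and $v$, give it the sign
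\[
s_e=\xi_u+\xi_v+z_e .
\]

\paragraph{Uniform distribution.} This is $\cD_\varnothing$. Its signs are uniform and independent of the matchings.

\paragraph{Planted distribution.} Given $0\le\theta\le1/2$, put each name in $W$ independently with probability $2^{-\theta}$, and sample from $\cD_W$.

\begin{lemma}\label{lem:promise}
A uniform instance is generic with probability $1-o(1)$. A planted instance is $11\theta$-balanced with probability at least $0.9$.
\end{lemma}

The proof is in Appendix~\ref{app:promise}. In the next three subsections we prove the following bound.

\begin{proposition}\label{prop:gap}
If an algorithm makes $1\le q\le n/2$ queries, its acceptance probabilities under the planted and uniform distributions differ by
\[
O\left(\sqrt{\frac{q^{3-\theta}}{n}+\frac{q^{3+\theta/2}}{n^{1+\theta/2}}}\right).
\]
\end{proposition}

\subsection{Analyzing the acceptance probability}

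Fix the algorithm. After a Hadamard transform on the sign qubit, a query acts as
\[
\ket{(u,j),y,b}\longmapsto(-1)^{bs_e}\ket{(u,j),y\oplus v,b},
\]
where $e$ is the name of the edge at $(u,j)$ and $v$ is its other endpoint.

For each fixed $W$ we define \emph{experiment $W$}. Besides the algorithm's registers, it has registers $\ket{D,T,Z}$, where $D$ is a database, $T\subseteq V$, and $Z\subseteq\cI\setminus W$. All three start empty. Each query is replaced by $CP_WC$, where $P_W$ permutes basis states as follows. If $D$ has no edge at the queried port $(u,j)$, nothing changes. Otherwise, let $e$ and $v$ be the name and other endpoint of that edge. Then $y$ becomes $y\oplus v$ and, if $b=1$,
\begin{equation}\label{eq:update}
T\mapsto T\triangle\{u,v\},\qquad Z\mapsto Z\triangle(\{e\}\setminus W).
\end{equation}
Let $a_W$ be the acceptance probability in experiment $W$.

\begin{lemma}\label{lem:sim}
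The acceptance probability under $\cD_W$ differs from $a_W$ by $O(q/\sqrt n)$.
\end{lemma}

\begin{proof}
Fix $\xi$ and $z$. A port consists of an index in $[n]$ and one of six \emph{types}, namely its side and color. We implement a query in six steps, one for each type $\tau$. First make a swap query of type $\tau$ at the given index, into a blank ancilla. If the queried port has type $\tau$ and the ancilla holds a vertex $v$, add $v$ to $y$ and apply the phase $(-1)^{b(\xi_u+\xi_v+z_e)}$. Then repeat the swap query, which restores the ancilla.

By Theorem~\ref{thm:CM}, compressing these $12q$ swap queries costs $O(q/\sqrt n)$. The middle operation of each step changes neither the port nor the database, so the two compression operators next to it cancel. On a given port, the five steps of other types are therefore the identity. The remaining step applies $C$, then the update of $y$ and the phase determined by the recorded edge (if there is one), and then $C$ again.

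Finally, average over $\xi$ and $z$ by holding them in uniform superposition, and write these two registers in the Hadamard basis, indexed by sets $T$ and $Z$. Both sets start empty. Multiplication by $(-1)^{\xi_u+\xi_v+z_e}$ becomes~\eqref{eq:update}.
\end{proof}

We now compare experiment $\varnothing$ with experiment $W$. For $Z\subseteq\cI(D)$, let $\odd_D(Z)$ be the set of vertices incident to an odd number of the edges of $D$ named in $Z$. A pair $(T,Z)$ is \emph{consistent with $D$} if $Z\subseteq\cI(D)$ and $T=\odd_D(Z)$. Let $D[W]$ be the spanning subgraph of $D$ formed by the edges with names in $W$. Let $K^W_D(v)$ be the vertex set of the component of $v$ in $D[W]$. Define
\[
J_W\ket{D,T,Z}=
\begin{cases}
\ket{D,T,Z\setminus W}&\text{if $(T,Z)$ is consistent with $D$ and $D[W]$ is a forest},\\
0&\text{otherwise}.
\end{cases}
\]
This map goes from the space of experiment $\varnothing$ to that of experiment $W$. It acts as the identity on the algorithm's registers and sends the initial state to the initial state.

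\begin{lemma}\label{lem:J}
We have $\|J_W\|\le1$ and $J_WP_\varnothing=P_WJ_W$.
\end{lemma}

\begin{proof}
Suppose $\ket{D,T,Z}$ and $\ket{D,T,Z'}$ have the same nonzero image. Then $Z\triangle Z'$ is a set of edges of the forest $D[W]$ in which every vertex has even degree, so it is empty. Hence $J_W$ is injective on the basis states that it does not annihilate, and $\|J_W\|\le1$.

The operator $P_\varnothing$ leaves $D$ unchanged. When it changes $(T,Z)$, it toggles an edge of $D$ in $Z$ and the endpoints of that edge in $T$. The new pair is therefore consistent exactly when the old one is. Deleting $W$ from $Z$ turns this update into~\eqref{eq:update}.
\end{proof}

Thus only $C$ can fail to commute with $J_W$. The next lemma is the main step. It charges this failure to components of $D[W]$, which can be much smaller than components of $D$.

\begin{lemma}\label{lem:comm}
Let $\psi$ be a unit vector in the space of experiment $\varnothing$, supported on databases with at most $n/2$ edges. Let $(u,j)$ and $D$ be the outcomes of measuring its port and database, and let $v$ be the color-$j$ partner of $u$ in $D$. Then
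\[
\|(CJ_W-J_WC)\psi\|^2\le\frac{24}n\,\E\bigl[\,|K_D^W(u)|+|K_D^W(v)|\,\bigr],
\]
where the second term is zero if there is no partner.
\end{lemma}

\begin{proof}
Both operators preserve the port and the block. It suffices to bound the contribution of one port and one block, and then to sum. Use the notation of~\eqref{eq:C}, so that $D$ now has no edge at $(u,j)$ and $|Y|\ge n/2$. Write the part of the state in this block as
\[
\psi=\ket D\psi_\bot+\sum_{v\in Y}\ket{D_v}\psi_v ,
\]
and abbreviate $K=K^W_D$. If $D[W]$ has a cycle, then $J_W$ vanishes on the block. So assume that it is a forest.

Let $J_\bot$ and $J_v$ be the actions of $J_W$ on the remaining registers when the database is $D$ and $D_v$, respectively. Put $E_v=J_v-J_\bot$ and $E=\sum_{v\in Y}\ket{D_v}\!\bra{D_v}\otimes E_v$. On the block we have $J_W=I\otimes J_\bot+E$, and so
\begin{equation}\label{eq:commutator}
CJ_W-J_WC=E\Phi-\Phi E.
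\end{equation}

We first describe the operators $E_v$. Let $B$ be the set of $v\in Y$ for which $D_v[W]$ has a cycle. Then $B\subseteq K(u)\setminus\{u\}$, and $E_v=-J_\bot$ for $v\in B$.

Now let $v\in Y\setminus B$, and let $e_v\notin\cI(D)$ be the name of the added edge. A pair $(T,Z)$ with $e_v\notin Z$ is consistent with $D_v$ exactly when it is consistent with $D$. A pair with $e_v\in Z$ is never consistent with $D$. Hence $E_v$ agrees with $J_v$ on the pairs in
\[
\mathcal S_v=\bigl\{\bigl(\odd_D(Z_0)\triangle\{u,v\},\ Z_0\cup\{e_v\}\bigr):Z_0\subseteq\cI(D)\bigr\}
\]
and vanishes on all other pairs. For distinct $v,v'\in Y\setminus B$ we have two facts.
\begin{enumerate}[label=(\alph*)]
\item \emph{The sets $\mathcal S_v$ and $\mathcal S_{v'}$ are disjoint.} Indeed, a pair in $\mathcal S_v$ determines $Z_0=Z\cap\cI(D)$, and then $T$ determines $v$.
\item \emph{The ranges of $E_v$ and $E_{v'}$ are orthogonal unless $K(v)=K(v')$.} Suppose the pairs given by $(v,Z_0)$ and $(v',Z_0')$ have the same image. Intersecting the second coordinates with $\cI(D)$ gives $Z_0\setminus W=Z_0'\setminus W$. So $Z_0\triangle Z_0'$ is a set of edges of $D[W]$. The first coordinates give $\odd_D(Z_0\triangle Z_0')=\{v,v'\}$. Every component contains an even number of vertices of odd degree, so $K(v)=K(v')$.
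\end{enumerate}

Let $\chi=\psi_\bot-|Y|^{-1/2}\sum_v\psi_v$, so that $\Phi\psi=\ket\phi\chi$ and $\|\chi\|^2\le2\|\psi\|^2$. By (a),
\[
\|E\Phi\psi\|^2=\frac1{|Y|}\sum_{v\in Y}\|E_v\chi\|^2\le\frac{|B|+1}{|Y|}\|\chi\|^2\le\frac{2|K(u)|}{|Y|}\|\psi\|^2 .
\]
For the other term, split the sum over $v$ into $B$ and $Y\setminus B$. Use Cauchy--Schwarz on $B$. On $Y\setminus B$, use (b) and then Cauchy--Schwarz within each component. This gives
\[
\|\Phi E\psi\|^2=\frac2{|Y|}\Bigl\|\sum_{v\in Y}E_v\psi_v\Bigr\|^2
\le\frac4{|Y|}\Bigl(|K(u)|\,\|\psi\|^2+\sum_{v\in Y}|K(v)|\,\|\psi_v\|^2\Bigr).
\]
By~\eqref{eq:commutator} and $|Y|\ge n/2$, the block contributes at most
\[
\frac{24}n\Bigl(|K(u)|\,\|\psi\|^2+\sum_{v\in Y}|K(v)|\,\|\psi_v\|^2\Bigr).
\]
Components can only grow when $D$ is replaced by $D_v$. Summing over ports and blocks proves the lemma.
\end{proof}

\subsection{Bounding the component sizes}

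Let $\psi^1,\dots,\psi^{2q}$ be the states of experiment $\varnothing$ just before the $2q$ applications of $C$. \emph{These states do not depend on $W$.} A query preserves the blocks of its port, so it adds at most one edge. Hence every $\psi^t$ is supported on databases with at most $q$ edges. On average, these databases have few cycles.

\begin{lemma}\label{lem:rank}
If $D$ is measured in any of the states $\psi^t$, then $\E[\beta(D)]\le8\sqrt{q^3/n}$.
\end{lemma}

\begin{proof}
Only $C$ changes the distribution of the database. On the block in~\eqref{eq:C}, the cycle rank is the observable $\beta(D)I+\Pi$. Here $\Pi$ projects onto those $\ket{D_v}$ for which $v$ is in the component of $u$ in $D$. There are at most $q$ such $v$, so $\|\Pi\phi\|^2\le2q/n$. Therefore
\[
\|C\Pi C-\Pi\|=\|\Pi\Phi-\Phi\Pi\|\le2\|\phi\|\,\|\Pi\phi\|\le4\sqrt{q/n}.
\]
The expectation starts at zero, and each of the $2q$ applications of $C$ changes it by at most this amount.
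\end{proof}

In a graph with few cycles, erasing a constant fraction of the edges shrinks the components by a polynomial factor.

\begin{lemma}\label{lem:perc}
Let $D$ be a fixed database with at most $q$ edges, where $q\ge1$. Let $W$ contain each name independently with probability $2^{-\theta}$, where $0\le\theta\le1/2$. Then every vertex $u$ satisfies
\[
\E_W|K_D^W(u)|\le40\,(\beta(D)+1)^\theta q^{1-\theta}.
\]
\end{lemma}

\begin{proof}
Let $F$ be a spanning tree of the component of $u$ in $D$. It has $m\le2q$ vertices. Let $A_0$ consist of $u$ and the endpoints of the edges of this component that are not in $F$. Let $F_0$ be the smallest subtree of $F$ containing $A_0$, and obtain $A$ from $A_0$ by adding the vertices of degree three in $F_0$. All leaves of $F_0$ lie in $A_0$, so $a:=|A|\le2|A_0|\le4(\beta(D)+1)$.

For a vertex $w\notin A$ of $F$, consider the paths in $F$ that start at $w$ and meet $A$ only in their last vertex. There are at most two of them. Otherwise, take three, with distinct ends in $A$. The median of these ends in $F$ is one of the ends or has degree three in $F_0$, so it belongs to $A$. It also lies on at least two of the three paths. Both of these would have to end there, a contradiction.

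If $w\in K_D^W(u)$, follow a path in $D[W]$ from $w$ to $u$ until it first meets $A$. This part uses only edges of $F$, because the other edges have both endpoints in $A$. Hence
\[
\Pr[w\in K_D^W(u)]\le2\cdot2^{-\theta\operatorname{dist}_F(w,A)},
\]
which also holds for $w\in A$. At most $\frac32a2^i$ vertices are at distance $i$ from $A$. Splitting at $r=\lfloor\log_2(m/a)\rfloor$ and using $2^{1-\theta}\ge\sqrt2$, we get
\[
\sum_w2^{-\theta\operatorname{dist}_F(w,A)}\le\frac32a\sum_{i=0}^r2^{(1-\theta)i}+m2^{-\theta(r+1)}\le7a^\theta m^{1-\theta}.
\]
The lemma follows from $14\cdot4^\theta\cdot2^{1-\theta}\le40$.
\end{proof}

\subsection{Combining everything}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Let $\Psi_W$ be the final state of experiment $W$. All steps of that experiment are unitary, and $J_W$ intertwines all steps other than $C$ exactly. A telescoping sum gives
\[
\|\Psi_W-J_W\Psi_\varnothing\|\le\delta_W:=\sum_{t=1}^{2q}\|(CJ_W-J_WC)\psi^t\|.
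\]
The map $J_W$ is a contraction and commutes with the measurement of the output. So $\sqrt{a_W}\le\sqrt{a_\varnothing}+\delta_W$ and $\sqrt{1-a_W}\le\sqrt{1-a_\varnothing}+\delta_W$. Together these give $|a_W-a_\varnothing|\le2\delta_W$.

Now average over $W$. Since $\psi^t$ does not depend on $W$, we may apply Lemma~\ref{lem:perc} to each measurement outcome in Lemma~\ref{lem:comm}. By Lemma~\ref{lem:rank} and the concavity of $x^\theta$,
\[
\E_W\|(CJ_W-J_WC)\psi^t\|^2\le\frac{1920}n\,q^{1-\theta}\Bigl(1+8\sqrt{q^3/n}\Bigr)^\theta .
\]
By Cauchy--Schwarz, $(\E_W\delta_W)^2$ is at most $4q^2$ times the right side. Since $(1+x)^\theta\le1+x^\theta$, this gives
\[
(\E_W\delta_W)^2=O\left(\frac{q^{3-\theta}}n+\frac{q^{3+\theta/2}}{n^{1+\theta/2}}\right).
\]
The error $O(q/\sqrt n)$ from Lemma~\ref{lem:sim} is absorbed by the first term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
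Take $\theta=\eta/11$. By Lemma~\ref{lem:promise}, for large $n$ a correct algorithm answers ``balanced'' with probability at least $0.6$ on planted instances and at most $0.4$ on uniform ones. Suppose it makes $q\le c_1n^{(2+\theta)/(6+\theta)}$ queries, where $c_1\le1/2$. Since $(3-\theta)(2+\theta)\le6+\theta$, the first term under the root in Proposition~\ref{prop:gap} is at most $c_1^2$. The second is at most $c_1^3$. For a small absolute constant $c_1$, this contradicts the gap of $0.2$. Finally,
\[
\frac{2+\theta}{6+\theta}=\frac13+\frac{2\theta}{3(6+\theta)}\ge\frac13+\frac\theta{10}.\qedhere
\]
\end{proof}

\subsection{Reduction to bipartiteness testing}\label{sec:layers}

We first stretch the edges into paths whose inner vertices have hidden labels. A \emph{signed permutation} is a permutation of $[n]\times\Ftwo$ of the form $(x,b)\mapsto(\pi(x),b+s_x)$. These form a group, and a base instance is a triple $g=(g_1,g_2,g_3)$ of them.

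\begin{definition}[Layered instance]
An $L$-layered instance is a family of signed permutations $g_{j,i}$ with $j\in[3]$ and $i\in[L]$. A query to layer $i$ returns $g_{j,i}(x,0)$ or $g_{j,i}^{-1}(x,0)$ for chosen $j$ and $x$. The \emph{product} of the instance is the base instance $H$ with $g_j=g_{j,L}\circ\dots\circ g_{j,1}$.
\end{definition}

A layered instance defines a signed graph $H_L$. Its vertices are the triples $(x,j,i)$ with $0\le i\le L$, where the three colors are identified when $i=0$ and when $i=L$. Each $g_{j,i}$ gives a signed perfect matching between levels $i-1$ and $i$ of color $j$. Thus $H_L$ has $(3L-1)n$ vertices and $3Ln$ edges. It is obtained from $H$ by replacing each edge $e$ with a path of $L$ edges whose signs sum to $s_e$. In particular, $\fr(H_L)=\fr(H)$.

The next lemma rests on the fact that the adversary bound charges each query only for the squared norm on which it acts. This is the principle behind the quantum Las Vegas complexity of Belovs and Yolcu~\cite{BY23}. We include the short calculation.

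\begin{lemma}\label{lem:layers}
Let $f$ be a partial Boolean function on base instances, and let $f_L$ apply $f$ to the product of an $L$-layered instance. Then $Q(f_L)=\Omega(L\cdot Q(f))$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ compute $f_L$ with $q$ queries. Given a base instance $g$, choose $i^*\in[L]$ and all $g_{j,i}$ with $i\ne i^*$ uniformly and independently. Define the $g_{j,i^*}$ so that the product is $g$. For each $g$, the result is uniform among layered instances with product $g$, and it is independent of $i^*$.

Run $\mathcal A$ on this instance, keeping the random choices in a control register. Only queries to layer $i^*$ involve $g$. So each query can be simulated by two calls to $g$, both controlled on a flag that says that the queried layer is $i^*$. The state of $\mathcal A$ depends only on the layered instance. Hence, for every $g$ and at every call, the flag is set with probability exactly $1/L$.

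Let $\Gamma$ be optimal in Theorem~\ref{thm:adv}, with top singular vectors $a$ and $b$ of unit length. Let $\psi_g$ be the current state of the simulation on input $g$, and put $w=\sum_{g,g'}\Gamma_{gg'}a_gb_{g'}\langle\psi_g,\psi_{g'}\rangle$. We use the inequality
\[
\Bigl|\sum_{g,g'}M_{gg'}\langle x_g,y_{g'}\rangle\Bigr|\le\|M\|\Bigl(\sum_g\|x_g\|^2\Bigr)^{1/2}\Bigl(\sum_{g'}\|y_{g'}\|^2\Bigr)^{1/2},
\]
valid for every matrix $M$ and all vectors $x_g,y_{g'}$. Initially $w=\|\Gamma\|$. At the end, split the states according to the output. With $e_0,e_1\le1/3$ denoting the weighted error probabilities, this gives
\[
|w|\le\|\Gamma\|\bigl(\sqrt{e_0(1-e_1)}+\sqrt{e_1(1-e_0)}\bigr)\le\tfrac{2\sqrt2}3\|\Gamma\|.
\]
Only calls to $g$ change $w$. Let $\Pi_p$ project onto the states in which the flag is set and port $p$ is queried. On this subspace the oracles for $g$ and $g'$ agree unless $\Delta_p(g,g')=1$. Applying the inequality with $M=\Gamma\circ\Delta_p$ before and after a call, we see that the call changes $w$ by at most
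\[
2\sum_p\Bigl(\sum_ga_g^2\|\Pi_p\psi_g\|^2\Bigr)^{1/2}\Bigl(\sum_{g'}b_{g'}^2\|\Pi_p\psi_{g'}\|^2\Bigr)^{1/2}\le\frac2L .
\]
Therefore $(1-2\sqrt2/3)\|\Gamma\|\le4q/L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Set $n=\lceil7\eps dN\rceil$, $L=\lfloor N/(9n)\rfloor$, and $\eta=\eps'/(8\eps)\le1/16$. For large $C_0$ we have $n_0\le n\le8\eps dN$. Hence $L\ge\lfloor1/(72\eps d)\rfloor\ge1$ and $L=\Omega(1/\eps)$.

We apply the path gadget used in~\cite{KSS26} to $H_L$. Reserve two new vertices for each edge, indexed by its color, its layer, and its endpoint on the lower level. Use them to replace the edge by a path of length two if its sign is $0$, and of length three if its sign is $1$. This takes at most $9Ln\le N$ vertices, and all unused vertices are isolated. The resulting $N$-vertex graph $G$ is simple and has maximum degree three. Each adjacency list is determined by $O(1)$ queries to the layered instance, so a quantum query to $G$ costs $O(1)$ such queries.

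In $G$, the edges of the product $H$ have become internally disjoint paths, and the path of $e$ has length congruent to $s_e$ modulo $2$. Given a $2$-coloring of $V$, this path can be colored properly if $e$ is not violated. Otherwise exactly one of its edges has to be deleted. So the number of changes needed to make $G$ bipartite is $\fr(H)$.

If $H$ is $\eta$-balanced, this number is at most $\eta n\le\eps'dN$. If $H$ is generic, it is at least $0.15n\ge\eps dN$. By Theorem~\ref{thm:base} and Lemma~\ref{lem:layers}, a tester makes $\Omega(Ln^{1/3+\eta/110})$ queries, which gives the stated bound.
\end{proof}

\section{Quantum query lower bound for expansion testing}\label{sec:exp}

\begin{theorem}[Formal version of Theorem~\ref{thm:inf-exp}]\label{thm:exp}
There are absolute constants $c,\alpha_0,C_0>0$ such that the following holds. Let $d\ge3$, $C_0/N\le\alpha\le\alpha_0$, $0<\alpha'\le\alpha$, and $0<\eps\le\alpha'/(3d)$. Distinguishing $\alpha$-expanders from graphs that are $\eps$-far from all $\alpha'$-expanders requires
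\[
\Omega\bigl(\alpha^{-1}(\alpha N)^{1/3+c\alpha'/\alpha}\bigr)
\]
quantum queries.
\end{theorem}

Here the two kinds of instances exchange roles. Generic instances give expanders, and nearly balanced instances give graphs with a sparse cut.

\subsection{Description of our hard instances}

\paragraph{Setting up parameters.}
Let $\kappa=h_0/162$ and $\alpha_0=\kappa/2$, and set
\[
L=\lfloor\kappa/\alpha\rfloor\ge2,\qquad n=\Bigl\lfloor\frac N{6L-2}\Bigr\rfloor,\qquad\eta=\frac{\alpha'L}4 .
\]
Then $\kappa\alpha'/(8\alpha)\le\eta\le1/10$. With $C_0\ge\max\{n_0,10\}$ we also have $\max\{n_0,10\}\le\alpha N\le n\le N/(5L)$.

\paragraph{Construction.}
Take an $L$-layered instance with product $H$. The double cover of $H_L$ has $(6L-2)n$ vertices, and it is simple because $L\ge2$. Let $r=N-(6L-2)n$, so that $0\le r<6L-2\le N/10$. Fix a vertex $z_0$ of the cover on level $1$, independently of the input. It has degree two. Obtain $G$ by attaching a path of $r$ new vertices to $z_0$. Then $G$ has $N$ vertices and maximum degree three. A query to $G$ costs $O(1)$ queries to the layered instance.

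\begin{lemma}\label{lem:exp-yes}
If $H$ is generic, then $G$ is an $\alpha$-expander.
\end{lemma}

\begin{proof}
The double cover of $H_L$ is $\widetilde H$ with each edge replaced by a path of length $L$. Group each vertex of $V_0\times\Ftwo$ with the inner vertices of its three paths, and add the attached path to the group of $z_0$. Leave each vertex of $V_1\times\Ftwo$ on its own. The groups are connected, have at most $9L$ vertices, and contract to $\widetilde H$. Lemma~\ref{lem:contract} gives $h(G)\ge h_0/(54L)$. So $G$ has vertex expansion at least $\kappa/L\ge\alpha$.
\end{proof}

\begin{lemma}\label{lem:exp-no}
If $H$ is $\eta$-balanced, then $G$ is $\alpha'/(3d)$-far from every $\alpha'$-expander.
\end{lemma}

\begin{proof}
Let $\xi$ be a labeling of $H_L$ that violates at most $\eta n$ edges, and put $U=\{(w,\xi_w):w\in V(H_L)\}$. After flipping all labels if necessary, $z_0\notin U$. We have $|U|=(N-r)/2\in[0.45N,N/2]$. The only edges of $G$ leaving $U$ are the two lifts of each violated edge. Hence $|\partial_G(U)|\le2\eta n\le\alpha'N/10$.

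In an $\alpha'$-expander, the same set has at least $0.45\alpha'N$ outside neighbors. Changing one edge increases their number by at most one. So at least $0.35\alpha'N>\alpha'N/3$ changes are needed.
\end{proof}

\subsection{Combining everything}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By Lemmas~\ref{lem:exp-yes} and~\ref{lem:exp-no}, a tester decides whether the product of a layered instance is generic or $\eta$-balanced. By Theorem~\ref{thm:base} and Lemma~\ref{lem:layers}, it makes $\Omega(Ln^{1/3+\eta/110})$ queries. Since $L\ge\kappa/(2\alpha)$, $n\ge\alpha N$, and $\eta\ge\kappa\alpha'/(8\alpha)$, the theorem holds with $c=\kappa/880$.
\end{proof}

\begin{corollary}
Fix $d\ge3$ and $0<\alpha\le\alpha_0$. For all sufficiently small constants $\alpha'>0$ and $0<\eps\le\alpha'/(3d)$, the quantum query complexity of expansion testing is $N^{1/3+\Theta(\alpha')}$. The constants in the exponent depend only on $d$ and $\alpha$.
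\end{corollary}

\begin{proof}
The lower bound is Theorem~\ref{thm:exp}. By~\cite{ACL11}, there is $c_d>0$ such that, for $0<\mu<1/4$, one can distinguish $\alpha$-expanders from graphs that are $\eps$-far from $(c_d\mu\alpha^2)$-expanders with $\widetilde O(N^{1/3+3\mu})$ quantum queries. Take $\mu=\alpha'/(c_d\alpha^2)$.
\end{proof}

\section{Quantum query upper bound for bipartiteness testing}\label{sec:upper}

\begin{theorem}[Upper bound in Theorem~\ref{thm:inf-bip}]\label{thm:upper}
For every $\eps\in(0,1)$, bipartiteness of $N$-vertex graphs of maximum degree at most $d$ can be $\eps$-tested with $O(\eps^{-5}N^{1/3})$ quantum queries.
\end{theorem}

In this section $G=([N],E)$ is the input graph. A \emph{seed} is a nonempty set $S\subseteq[N]$ with a coloring $\chi:S\to\{\pm1\}$. Define the \emph{energy} of a function $f:[N]\to\mathbb R$ and the \emph{capacity} of a seed by
\[
\cE(f)=\sum_{uv\in E}(f(u)+f(v))^2,\qquad\capa(S,\chi)=\min\{\cE(f):f|_S=\chi\}.
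\]
If $\chi$ extends to a proper $2$-coloring of $G$, the capacity is zero. We show how to find a seed of large capacity when $G$ is far from bipartite, and then how to detect large capacity.

\subsection{Finding a seed of large capacity}

The following lemma is a consequence of Trevisan's partitioning argument~\cite{Tre12}. Appendix~\ref{app:core} gives the proof.

\begin{lemma}\label{lem:core}
If $G$ is $\eps$-far from bipartite, there is a set $V^*\subseteq[N]$ with $|V^*|\ge\eps N$ such that every $f:[N]\to\mathbb R$ satisfies $\cE(f)\ge\frac{\eps^2d}8\sum_{v\in V^*}f(v)^2$. In particular, every seed has $\capa(S,\chi)\ge\frac{\eps^2d}8|S\cap V^*|$.
\end{lemma}

We use the random walk that picks a uniform $i\in[d]$, moves to the $i$-th neighbor if there is one, and otherwise stays. The uniform distribution is stationary for this walk. The \emph{sign} of a segment of the walk is $(-1)^k$, where $k$ is the number of moves in it. An \emph{excursion} from $u\in S$ runs until the first positive time at which the walk is in $S$. If it has sign $\sigma$ and ends at $u'$, we call it \emph{conflicting} when $\chi(u)\sigma\chi(u')=-1$. The next lemma is a signed form of the usual relation between escape probabilities and conductance.

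\begin{lemma}\label{lem:excursion}
An excursion from a uniform vertex of $S$ is conflicting with probability at least $\capa(S,\chi)/(2d|S|)$.
\end{lemma}

\begin{proof}
If the component of $v$ meets $S$, run the walk from $v$ until it is in $S$, allowing time zero. Let $f(v)$ be the expectation of its sign times the color of its endpoint. Put $f=0$ on the other components. Then $f|_S=\chi$. The signed average of $f$ after one step is
\[
(Pf)(v)=f(v)-\frac1d\sum_{w:\,vw\in E}(f(v)+f(w)).
\]
Conditioning on the first step gives $Pf=f$ outside $S$. For $u\in S$ it gives $\chi(u)(Pf)(u)=1-2b_u$, where $b_u$ is the probability that an excursion from $u$ is conflicting. Therefore
\[
\frac{\capa(S,\chi)}d\le\frac{\cE(f)}d=\sum_vf(v)\bigl(f(v)-(Pf)(v)\bigr)=2\sum_{u\in S}b_u.\qedhere
\]
\end{proof}

To choose a seed, run a walk $X_0,\dots,X_{m-1}$ from a uniform vertex. Let $\sigma_t$ be the sign of its first $t$ steps. If some vertex is visited with both signs, the walk has found an odd cycle. Otherwise, let $S$ be the set of visited vertices and put $\chi(X_t)=\sigma_t$. If $G$ is bipartite, this $\chi$ always extends to a proper $2$-coloring.

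\begin{lemma}\label{lem:seed}
Suppose $G$ is $\eps$-far from bipartite. With probability at least $\eps^3/32$, the walk finds an odd cycle or gives a seed with $|S|\ge\eps^3m/32$ and $\capa(S,\chi)\ge\eps^5dm/256$.
\end{lemma}

\begin{proof}
For the analysis, continue the walk forever. Call a time $t<m$ \emph{good} if $X_t\in V^*$ and the segment from time $t$ to the next visit to $X_t$ has sign $-1$. Since $X_t$ is uniform, it lies in $V^*$ with probability at least $\eps$. Given $X_t=u\in V^*$, Lemmas~\ref{lem:core} and~\ref{lem:excursion} for the seed $\{u\}$ show that $t$ is good with probability at least $\eps^2/16$.

The fraction of good times thus lies in $[0,1]$ and has mean at least $\eps^3/16$. So with probability at least $\eps^3/32$ there are at least $\eps^3m/32$ good times. If no odd cycle is found, each good time $t$ is the last visit to $X_t$ before time $m$. The good times then give distinct vertices of $S\cap V^*$, and Lemma~\ref{lem:core} gives the bound on the capacity.
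\end{proof}

\subsection{Detecting large capacity}

The next lemma adapts the quantum walk of Belovs~\cite{Bel13} to our energy.

\begin{lemma}\label{lem:detect}
Given a seed $(S,\chi)$ and $\gamma>0$, there is a quantum algorithm with $O(1+\sqrt{N/\gamma})$ queries that behaves as follows. It accepts with probability at least $1/2$ if $\chi$ extends to a proper $2$-coloring of $G$, and with probability at most $1/4$ if $\capa(S,\chi)\ge\gamma$.
\end{lemma}

\begin{proof}
Use an orthonormal basis consisting of a vector $e_\star$ and vectors $e_{v,i}$ for $(v,i)\in[N]\times[d]$. If $w$ is the $i$-th neighbor of $v$ and $v$ is the $i'$-th neighbor of $w$, set $Fe_{v,i}=-e_{w,i'}$. Let $F$ fix all other basis vectors. This reflection costs $O(d)$ queries. Let $\Pi=(I-F)/2$ be the projector onto its $-1$ eigenspace. For $f:[N]\to\mathbb R$ and $t\in\mathbb R$, put
\[
x(f,t)=t\sqrt{dN}\,e_\star+\sum_{v,i}f(v)e_{v,i},\qquad\text{so that}\qquad\|\Pi x(f,t)\|^2=\cE(f)/2 .
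\]
The subspace $\mathcal X=\{x(f,t):f|_S=t\chi\}$ depends only on the seed. So the reflection $R$ that fixes $\mathcal X$ and negates $\mathcal X^\perp$ costs no queries. Set
\[
U=RF,\qquad M=\bigl\lceil\sqrt{8dN/\gamma}\,\bigr\rceil,\qquad A=\frac1{2M}\sum_{k=0}^{M-1}U^k(I+U).
\]
Then $A=\sum_{k=0}^Mw_kU^k$ is a convex combination. The algorithm prepares a control state $\sum_k\sqrt{w_k}\ket k$, applies $U^k$ to $e_\star$, and accepts if the control is found in its initial state. It makes $O(M)$ queries and accepts with probability $\|Ae_\star\|^2$.

Suppose $\chi$ extends to a proper coloring $f:[N]\to\{\pm1\}$. Then $x=x(f,1)$ is fixed by $F$ and $R$, and hence by $A^\dagger$. Therefore $\|Ae_\star\|^2\ge\langle x,e_\star\rangle^2/\|x\|^2=1/2$.

Suppose instead that $\capa(S,\chi)\ge\gamma$. Every $x=x(f,t)\in\mathcal X$ satisfies
\[
\|\Pi x\|^2\ge\frac{t^2\gamma}2=\frac\gamma{2dN}\langle e_\star,x\rangle^2 .
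\]
So $\Pi x\mapsto\langle e_\star,x\rangle$ is a well-defined linear functional on $\Pi\mathcal X$. It is represented by a vector $y\in\Pi\mathcal X$ with $\|y\|^2\le2dN/\gamma$. This vector satisfies $Fy=-y$ and $e_\star-y\perp\mathcal X$. Hence $U(e_\star+y)=R(e_\star-y)=y-e_\star$, that is, $(I+U)e_\star=(I-U)y$. The sum defining $A$ now telescopes to $Ae_\star=(I-U^M)y/(2M)$. Thus $\|Ae_\star\|^2\le\|y\|^2/M^2\le1/4$.
\end{proof}

\subsection{Combining everything}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Set $m=\lceil\eps^{-5/3}N^{1/3}\rceil$ and $\gamma=\eps^5dm/256$, and perform $r=\lceil64/\eps^3\rceil$ independent rounds. In each round, run the random walk and reject if it finds an odd cycle. Otherwise run the algorithm of Lemma~\ref{lem:detect} on the seed $O(\log r)$ times, and reject if fewer than $3/8$ of the runs accept. In either case of that lemma, this vote errs with probability at most $1/(10r)$. Accept if no round rejects.

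A bipartite graph is accepted with probability at least $0.9$. If $G$ is $\eps$-far from bipartite, the event of Lemma~\ref{lem:seed} occurs in some round with probability at least $1-e^{-2}$. So $G$ is rejected with probability at least $1-e^{-2}-0.1>2/3$. The number of queries is
\[
O\bigl(r\,(m+\sqrt{N/\gamma}\,)\log r\bigr)=O\bigl(\eps^{-14/3}\log(2/\eps)\,N^{1/3}\bigr)=O(\eps^{-5}N^{1/3}).\qedhere
\]
\end{proof}

Replacing the quantum walk by one excursion gives a classical tester that matches the $\Omega(\sqrt N)$ lower bound of~\cite{GR02}.

\begin{corollary}\label{cor:classical}
Bipartiteness of bounded-degree graphs has a classical $\eps$-tester with one-sided error that makes $\mathrm{poly}(1/\eps)\cdot\sqrt N$ queries.
\end{corollary}

\begin{proof}
Choose a seed with $m=\lceil\sqrt N\rceil$. Then run an excursion from a uniform vertex of $S$ for at most $2^{15}\eps^{-8}\sqrt N$ steps. Reject if the first walk finds an odd cycle or the excursion ends in a conflict. A bipartite graph is never rejected.

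Suppose the seed satisfies the bounds of Lemma~\ref{lem:seed}. Since $|S|\le m$, Lemma~\ref{lem:excursion} shows that the full excursion is conflicting with probability at least $\eps^5/512$. By Kac's return-time formula, applied in the component containing $S$, its expected length is at most $N/|S|\le32\eps^{-3}\sqrt N$. By Markov's inequality, it is cut off with probability at most $\eps^5/1024$. So an $\eps$-far graph is rejected with probability $\Omega(\eps^8)$, and $O(\eps^{-8})$ repetitions suffice.
\end{proof}

\begin{thebibliography}{CKKMP18}

\bibitem[ACL11]{ACL11} A.~Ambainis, A.~M. Childs, and Y.-K. Liu. Quantum property testing for bounded-degree graphs. In \emph{APPROX-RANDOM}, pages 365--376, 2011. arXiv:1012.3174.

\bibitem[Ape19]{Ape19} S.~Apers. Quantum walk sampling by growing seed sets. In \emph{ESA}, 2019.

\bibitem[Ape20]{Ape20} S.~Apers. Expansion testing using quantum fast-forwarding and seed sets. \emph{Quantum}, 4:323, 2020.

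\bibitem[Bel13]{Bel13} A.~Belovs. Quantum walks and electric networks. arXiv:1302.3143, 2013.

\bibitem[BR18]{BR18} A.~Belovs and A.~Rosmanis. Adversary lower bounds for the collision and the set equality problems. \emph{Quantum Information and Computation}, 18, 2018.

\bibitem[BY23]{BY23} A.~Belovs and D.~Yolcu. One-way ticket to Las Vegas and the quantum adversary. arXiv:2301.02003, 2023.

\bibitem[Car25]{Car25} J.~Carolan. Compressed permutation oracles. Preprint, 2025.

\bibitem[CGZ26]{CGZ26} A.~Cornelissen, A.~S. Gilani, and X.~Zhou. A quantum lower bound for triangle finding. arXiv:2611.06751, 2026.

\bibitem[CKKMP18]{CKKMP18} A.~Chiplunkar, M.~Kapralov, S.~Khanna, A.~Mousavifar, and Y.~Peres. Testing graph clusterability: Algorithms and lower bounds. In \emph{FOCS}, 2018. arXiv:1808.04807.

\bibitem[CM26]{CM26} J.~Carolan and C.~Majenz. Compressed permutation oracles revisited. arXiv:2609.28469, 2026.

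\bibitem[EKPS00]{EKPS00} W.~Evans, C.~Kenyon, Y.~Peres, and L.~J. Schulman. Broadcasting on trees and the Ising model. \emph{Annals of Applied Probability}, 10(2):410--433, 2000.

\bibitem[FR26]{FR26} Y.~Fei and R.~Rubinfeld. Testing bipartiteness in logarithmic rounds. arXiv:2606.13583, 2026.

\bibitem[Fri08]{Fri08} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Memoirs of the AMS}, 195(910), 2008.

\bibitem[GR99]{GR99} O.~Goldreich and D.~Ron. A sublinear bipartiteness tester for bounded degree graphs. \emph{Combinatorica}, 19:335--373, 1999.

\bibitem[GR02]{GR02} O.~Goldreich and D.~Ron. Property testing in bounded degree graphs. \emph{Algorithmica}, 32:302--343, 2002.

\bibitem[HL\v{S}07]{HLS07} P.~H{\o}yer, T.~Lee, and R.~\v{S}palek. Negative weights make adversaries stronger. In \emph{STOC}, 2007.

\bibitem[HLW06]{HLW06} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bulletin of the AMS}, 43(4):439--561, 2006.

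\bibitem[KSS26]{KSS26} C.~Kayal, S.~Sen, and D.~Szab\'o. Near-optimal quantum query lower bounds on bipartiteness and expansion testing in the bounded-degree graph model. arXiv:2610.01752, 2026.

\bibitem[LMR\v{S}S11]{LMRSS11} T.~Lee, R.~Mittal, B.~W. Reichardt, R.~\v{S}palek, and M.~Szegedy. Quantum query complexity of state conversion. In \emph{FOCS}, 2011.

\bibitem[Mel26]{Mel26} N.~Melissaris. Testing expansion without connectivity via return probabilities. arXiv:2611.32677, 2026.

\bibitem[Tre12]{Tre12} L.~Trevisan. Max Cut and the smallest eigenvalue. \emph{SIAM Journal on Computing}, 41(6):1769--1786, 2012.

\bibitem[Yos11]{Yos11} Y.~Yoshida. Lower bounds on query complexity for testing bounded-degree CSPs. In \emph{CCC}, 2011.

\bibitem[Zha19]{Zha19} M.~Zhandry. How to record quantum queries, and applications to quantum indifferentiability. In \emph{CRYPTO}, 2019.

\end{thebibliography}

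\appendix
\section{Remaining proofs}

\subsection{Proof of Lemma~\ref{lem:contract}}\label{app:contract}

We may assume $h(G')>0$. Fix a cut $(U,U^c)$ of $G$ with $X$ crossing edges. Let $A$ be the set of parts contained in $U$, let $A'$ be the set of parts contained in $U^c$, and let $B$ be the set of remaining parts. Each part in $B$ is connected and so contains a crossing edge. Hence $X\ge|B|+e_{G'}(A,A')$, and
\[
h(G')\min\{|A|,|A'|\}\le e_{G'}(A,A'\cup B)\le e_{G'}(A,A')+\Delta|B|\le\Delta X .
\]
Since $h(G')\le\Delta$, we conclude that
\[
\min\{|U|,|U^c|\}\le b\bigl(\min\{|A|,|A'|\}+|B|\bigr)\le\frac{2b\Delta}{h(G')}X .
\]
This is the claimed bound.\qed

\subsection{Proof of Lemma~\ref{lem:promise}}\label{app:promise}

In a planted instance, $\xi$ violates $e$ exactly when $z_e=1$. The expected number of such edges is $\frac32n(1-2^{-\theta})\le1.1\theta n$. Markov's inequality gives the second claim. For $\theta=0$ there are no such edges.

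Now consider a uniform instance. As in~\cite{KSS26}, a fixed labeling violates at most $1/20$ of the $3n$ edges with probability at most $2^{-3n(1-h_2(1/20))}$, where $h_2$ is the binary entropy. Since $h_2(1/20)<0.29$, a union bound over the $2^{2n}$ labelings gives $\fr(H)\ge0.15n$ except with probability $2^{-0.13n}$.

Contracting the edges of color $1$ gives the $4$-regular multigraph generated by $\pi_1^{-1}\pi_2$ and $\pi_1^{-1}\pi_3$, which are independent uniform permutations. By Friedman's theorem~\cite{Fri08}, for every fixed $\delta>0$ its second adjacency eigenvalue $\lambda_2$ is at most $2\sqrt3+\delta$ with probability $1-o(1)$. So we may assume $\lambda_2\le3.5$. Its edge expansion is then at least $(4-\lambda_2)/2\ge1/4$ by~\cite[Theorem~4.11]{HLW06}. Lemma~\ref{lem:contract} gives $h(H)\ge1/64$.

It remains to deduce $h(\widetilde H)\ge h_0$. Let $U\subseteq V\times\Ftwo$ have $|U|\le2n$ and $X$ crossing edges. Let $A_i$ be the set of vertices of $H$ with exactly $i$ copies in $U$. Then $|U|=|A_1|+2|A_2|$, and so $|A_2|\le n$. An edge of $H$ between different classes has a lift that crosses the cut. Therefore
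\[
|A_2|\le64X\qquad\text{and}\qquad\min\{|A_1|,2n-|A_1|\}\le64X .
\]
If $|A_1|\le64X$, then $|U|\le192X$. Otherwise at most $64X$ vertices lie outside $A_1$. Label each vertex of $A_1$ by its copy in $U$, and label the other vertices arbitrarily. A violated edge inside $A_1$ has a lift that crosses the cut, and at most $192X$ edges are not inside $A_1$. So $0.15n\le\fr(H)\le193X$, and $|U|\le2n\le2600X$.\qed

\subsection{Proof of Lemma~\ref{lem:core}}\label{app:core}

Start with $V^*=[N]$, and write $E^*$ for the set of edges inside the current $V^*$. Suppose some $y\in\{0,\pm1\}^{V^*}$ violates
\begin{equation}\label{eq:ratio}
\sum_{uv\in E^*}|y_u+y_v|\ge\frac{\eps d}2\sum_{v\in V^*}|y_v| .
\end{equation}
Then $y\ne0$. Delete the edges $uv\in E^*$ with $y_u+y_v\ne0$, and remove the support of $y$ from $V^*$. After these deletions, the support is properly colored by $y$ and has no edge to the rest of the graph. We have deleted at most $\eps d/2$ edges per removed vertex. Repeat until~\eqref{eq:ratio} holds for all $y$.

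Deleting the final $E^*$ as well leaves a bipartite graph. Hence $\eps dN\le\eps dN/2+d|V^*|/2$, and so $|V^*|\ge\eps N$.

Given $f$, apply~\eqref{eq:ratio} to $y_v=\operatorname{sgn}(f(v))\cdot\mathbf 1[f(v)^2>t]$ and integrate over $t>0$. An edge $uv$ contributes $|f(u)^2-f(v)^2|$ if $f(u)f(v)\le0$, and $f(u)^2+f(v)^2$ otherwise. In both cases this is at most $|f(u)+f(v)|\,(|f(u)|+|f(v)|)$. With $\Sigma=\sum_{v\in V^*}f(v)^2$, Cauchy--Schwarz gives
\[
\frac{\eps d}2\,\Sigma\le\sqrt{\cE(f)}\cdot\sqrt{2d\,\Sigma}.
\]
Thus $\cE(f)\ge\eps^2d\,\Sigma/8$.\qed

\end{document}
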